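\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\theoremstyle{definition}
\newtheorem{exl}[dfn]{Example}

\def\R{{\mathbb R}}
\def\H{{\mathbb H}}
\def\Sp{{\mathbb S}}
\def\phi{\varphi}
\def\inte{\operatorname{int}}

\title{Rigidity of unbounded convex hypersurfaces in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an intrinsic isometry between the boundaries of two convex domains of $\H^n$, $n\geq 3$, is a congruence if it comes from a quasi-isometry that is conformal almost everywhere on the ideal boundary, or if it extends to infinity with a graph of zero $(n-1)$-dimensional measure. No regularity and no group action are assumed. The proof counts fixed points of maps built from nearest point projections.

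As a consequence, quasiconformal rigidity of hyperbolic manifolds with bounded injectivity radius extends to manifolds with convex boundary, in all these dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the results}

Let $n\geq 3$. A \emph{convex domain} is a closed convex set $C\subsetneq\H^n$ with non-empty interior. It has a boundary $\partial C\subset\H^n$, which may be disconnected, and an ideal boundary $\partial_\infty C$ in the sphere at infinity. An \emph{intrinsic isometry} $f:\partial C\to\partial C'$ is a homeomorphism that preserves the lengths of curves. It is a \emph{congruence} if it is the restriction of an isometry of $\H^n$ sending $C$ onto $C'$.

Between compact domains, every intrinsic isometry is a congruence. This fails for unbounded domains, and the uniqueness part of the Weyl problem asks whether it becomes true once the conformal structure of the ideal boundary is taken into account. Recall that a quasi-isometry of $\H^n$ extends to a quasiconformal map of the sphere at infinity. We give the following answer in all dimensions.

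\begin{thm}\label{thm:main}
Let $C,C'\subset\H^n$ be convex domains. Let $F$ be a quasi-isometry of $\H^n$ with $F(C)=C'$, which restricts to an intrinsic isometry $f:\partial C\to\partial C'$. If the extension of $F$ to infinity is conformal at almost every point of $\partial_\infty C$, then $f$ is a congruence.
\end{thm}

The last hypothesis is empty when $\partial_\infty C$ has measure zero. In that case much less than a quasi-isometry is needed.

\begin{thm}\label{thm:graph}
Let $f:\partial C\to\partial C'$ be an intrinsic isometry that extends to a homeomorphism $\partial C\cup\partial_\infty C\to\partial C'\cup\partial_\infty C'$. If the set $\{(\lambda,f(\lambda)):\lambda\in\partial_\infty C\}$ has zero $(n-1)$-dimensional Hausdorff measure, then $f$ is a congruence.
\end{thm}

For domains of finite inradius we obtain a statement in which the sphere at infinity does not appear.

\begin{thm}\label{thm:thin}
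Let $C,C'\subset\H^n$ be convex domains that do not contain arbitrarily large balls. If an intrinsic isometry $\partial C\to\partial C'$ is a quasi-isometry for the distance of $\H^n$, then it is a congruence.
\end{thm}

A \emph{hyperbolic manifold with convex boundary} is a quotient $M=C/\Gamma$, where $\Gamma$ is a torsion-free discrete group of isometries preserving the convex domain $C$. It lies in the complete manifold $\hat M=\H^n/\Gamma$. In the next theorem the volume may be infinite and $\Gamma$ need not be finitely generated.

\begin{thm}\label{thm:manifold}
Let $M,M'$ be hyperbolic $n$-manifolds with convex boundary. Suppose that the injectivity radius of $\hat M$ is bounded from above on $M$. Let $h:\hat M\to\hat M'$ be a bi-Lipschitz homeomorphism with $h(M)=M'$, which preserves the lengths of the curves of $\partial M$. Then $h|_{\partial M}$ extends to an isometry $M\to M'$.
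\end{thm}

In the compact case, Theorem~\ref{thm:thin} needs only topological information on the interior.

\begin{cor}\label{cor:compact}
Let $h:M\to M'$ be a homotopy equivalence between compact hyperbolic $n$-manifolds with convex boundary, which restricts to an intrinsic isometry $\partial M\to\partial M'$. Then $h$ is homotopic to an isometry, relative to the boundary.
\end{cor}

\begin{exl}
In the half-space model, the map $x\mapsto |x|\,x$ is bi-Lipschitz for the hyperbolic metric. It sends the convex domain $\{1\leq |x|\leq 2\}$ onto $\{1\leq |x|\leq 4\}$, and it is isometric on both boundary hyperplanes. The two domains are not congruent. So conformality cannot be removed from Theorem~\ref{thm:main}, zero measure cannot be replaced by finite measure in Theorem~\ref{thm:graph}, and the bound on the inradius cannot be removed from Theorem~\ref{thm:thin}.
\end{exl}

Section~\ref{sec:history} compares these statements with the known ones. All of them are deduced in Section~\ref{sec:appl} from a single criterion, Theorem~\ref{thm:general}, whose proof goes as follows. Let $\pi$ and $\pi'$ be the nearest point projections onto $C$ and $C'$. The maps $f\circ\pi$ and $f^{-1}\circ\pi'$ are local contractions outside $C$ and $C'$, so their fixed points have index $1$. For one of the two possible orientations of $C'$, which depends on the parity of $n$, a degree computation shows that together they have at most two fixed points there (Section~\ref{sec:count}). On the other hand, if $f$ changes the length of a chord, then $C'$ can be moved to a position where there are three (Section~\ref{sec:three}).

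\subsection{Rigidity of convex hypersurfaces}\label{sec:history}

For compact domains the problem goes back to Cauchy and Cohn-Vossen. The next statement is due to Pogorelov and Milka for $n=3$. In higher dimensions it is due to Borisenko, after work of Sen'kin on $C^1$ hypersurfaces of the Euclidean space.

\begin{thm}[{\cite{Pog,Mil,Bor24}}]\label{thm:pog}
Every intrinsic isometry between the boundaries of two compact convex domains of $\H^n$ is a congruence.
\end{thm}

We do not use Theorem~\ref{thm:pog}. It is the case $\partial_\infty C=\emptyset$ of Theorem~\ref{thm:graph}.

Unbounded domains have been studied mainly in $\H^3$. The Weyl problem with conformal data at infinity was formulated there by Schlenker \cite{Sch21}. For convex hulls of quasicircles, existence was proved and uniqueness was asked in \cite{BDMS}. Uniqueness is known when the ideal boundary is small.

\begin{thm}[{\cite{LLR}}]\label{thm:llr}
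Let $C,C'\subset\H^3$ be convex domains whose ideal boundaries have zero length. Then every intrinsic isometry $\partial C\to\partial C'$ is a congruence.
\end{thm}

Zhao \cite{Zha} obtained the same conclusion for ideal boundaries with countably many components, all of them points or round discs. These two results assume nothing about $f$ at infinity, so they are not special cases of ours. On the other hand, Theorem~\ref{thm:main} puts no restriction on the size or the shape of the ideal boundary.

More is known under a cocompact group action, again for $n=3$. Schlenker \cite{Sch06} proved Corollary~\ref{cor:compact} for smooth strictly convex boundaries. Prosanov treated Fuchsian manifolds \cite{Pro20} and generic boundaries of polyhedral type \cite{Pro22}. The case of convex cores, conjectured by Thurston, was settled very recently by Dular and Schlenker.

\begin{thm}[{\cite{DS}}]
A convex cocompact hyperbolic structure on a $3$-manifold is determined by the induced metric on the boundary of its convex core.
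\end{thm}

For $n\geq4$, isometric convex hypersurfaces are congruent near corresponding points of strict convexity \cite{Bor25}. This does not make the problem local. The convex hull of a set of ideal points has no point of strict convexity, and a hyperplane can be bent in any dimension. Nor is there an existence theorem that would allow a continuity method. We know of no earlier version of our results for $n\geq 4$, apart from special cases such as totally geodesic boundaries, where one can double and apply the rigidity theory of Mostow, Sullivan and McMullen \cite{Mos,Sul,McM}.

Index arguments are classical in this subject. He and Schramm \cite{HS} prove the rigidity of circle domains by producing three fixed points of a map that can have only two. The closest argument to ours is that of Prosanov, Schlenker and Smith \cite{PSS}. They prove the infinitesimal rigidity of smooth convex surfaces in $3$-dimensional anti-de Sitter spacetimes by reducing a method of Vekua to the Poincar\'e--Hopf theorem, and by showing that generically the limit set carries no zero. Our count is a non-linear analogue, in which the sign of the indices comes from the Busemann--Feller lemma and not from an elliptic equation.

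\subsection{A quantitative version?}

Suppose that in Theorem~\ref{thm:main} the dilatation is only bounded by a number $k$ on $\partial_\infty C$. One may ask whether the distortion of the chords of $\partial C$ is bounded in terms of $k$ and $n$. Our proof does not show this, because a non-conformal fixed point at infinity may have negative index. We also leave aside convex sets with empty interior.

\section{Background}

\subsection{The nearest point projection}

We set $m=n-1$ and denote by $d$ the hyperbolic distance. Unless stated otherwise we use the Klein model: $\H^n$ is the open unit ball $B\subset\R^n$, bounded by the sphere $\Sp$. Isometries are projective maps, smooth near $\bar B$ and conformal on $\Sp$. For a convex domain $C$ we write
$$S=\partial C,\qquad \Lambda=\partial_\infty C,\qquad K=C\cup\Lambda~.$$
Then $K$ is a compact convex body of $\R^n$, $\partial K=S\cup\Lambda$ is a topological $m$-sphere, and $\Lambda\neq\Sp$. Primed letters refer to $C'$.

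The projection $\pi:\H^n\to C$ satisfies the following well-known strict form of the Busemann--Feller lemma, see \cite{EM}.

\begin{lem}\label{lem:BF}
If $p,q\in\H^n$ are at distances $a,b$ from $C$, then
\begin{equation}\label{eq:BF}
\sinh^2\frac{d(p,q)}2\geq\cosh a\,\cosh b\,\sinh^2\frac{d(\pi(p),\pi(q))}2~.
\end{equation}
In particular, a curve of length $l$ at distance at least $s$ from $C$ projects to a curve of length at most $l/\cosh s$.
\end{lem}

\begin{proof}
Let $x=\pi(p)$, $y=\pi(q)$, and suppose $\ell=d(x,y)>0$. In the hyperboloid model,
$$p=\cosh a\;x+\sinh a\;\nu,\qquad q=\cosh b\;y+\sinh b\;\mu~,$$
where $\nu,\mu$ are unit tangent vectors at $x,y$ (we take $\nu=0$ if $a=0$, and $\mu=0$ if $b=0$). Let $u_x,u_y$ be the unit velocities at $x$ and $y$ of the segment from $x$ to $y$. This segment lies in $C$, so $\langle\nu,u_x\rangle\leq0\leq\langle\mu,u_y\rangle$. Hence $\langle\nu,y\rangle\leq0$ and $\langle\mu,x\rangle\leq0$. Decomposing $\nu$ and $\mu$ along the plane spanned by $x,y$ and its orthogonal complement, we also get
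$$\langle\nu,\mu\rangle\leq\langle\nu,u_x\rangle\langle\mu,u_y\rangle\cosh\ell+1\leq1~.$$
Therefore
\begin{align*}
\cosh d(p,q)&\geq\cosh a\cosh b\cosh\ell-\sinh a\sinh b\\
&\geq1+\cosh a\cosh b\,(\cosh\ell-1)~,
\end{align*}
which is \eqref{eq:BF}. The statement on curves follows by taking fine partitions.
\end{proof}

A \emph{cap} is the closed part of $\bar B$ cut off by a support hyperplane of $C$, on the side opposite to $C$.

\begin{lem}\label{lem:ext}
The projection extends to a continuous map $\pi:\bar B\to K$ which is the identity on $K$. If $p\in\bar B\setminus K$, then $\pi(p)\in S$, and some cap contains both $p$ and $\pi(p)$.
\end{lem}

\begin{proof}
For $p\in\bar B$ and $x\in B$, let $h_p(x)=(1-p\cdot x)/\sqrt{1-|x|^2}$. The sublevel sets of $h_p$ are the balls, or the horoballs, centred at $p$. They are strictly convex. If $p\notin\Lambda$, then $h_p(x)\to\infty$ as $x$ approaches $\Lambda$, locally uniformly in $p$. So $h_p$ has a unique minimum point $\pi(p)$ on $C$, which depends continuously on $p\in\bar B\setminus\Lambda$. If $p\notin K$, this point lies on $S$, and the tangent hyperplane to the level set of $h_p$ at $\pi(p)$ separates $p$ from $C$.

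Set $\pi(\lambda)=\lambda$ for $\lambda\in\Lambda$. Along a ray of $C$ ending at $\lambda$, the function $h_\lambda$ tends to $0$. Hence $\min_Ch_p\to0$ when $p\to\lambda$ with $p\notin\Lambda$. Since $1-p\cdot\pi(p)\leq\min_Ch_p$, we get $\pi(p)\to\lambda$.
\end{proof}

We finally set $\pi(p)=\pi(p/|p|)$ for $|p|>1$. Thus $\pi$ is continuous on $\R^n$ and retracts $\R^n\setminus\inte K$ onto $\partial K$.

\subsection{Conformal points}

A point $\lambda\in\Lambda$ is \emph{full} if the Euclidean distance from $z$ to $\Lambda$ is $o(|z-\lambda|)$ as $z\to\lambda$ in $\Sp$. For example, Lebesgue density points of $\Lambda$ are full. Let $\Pi$ be the orthogonal projection of $\R^n$ onto $\lambda^\perp$.

\begin{lem}\label{lem:full}
Let $\lambda$ be a full point, and let $p\to\lambda$ in $\R^n\setminus\inte K$, $p\neq\lambda$. Set $\delta=|p-\lambda|$. Then the caps containing $p$ have Euclidean diameter $o(\delta)$, and
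\begin{equation}\label{eq:full}
\pi(p)=\lambda+\Pi(p-\lambda)+o(\delta),\qquad(p-\lambda)\cdot\lambda\geq-o(\delta)~.
\end{equation}
\end{lem}

\begin{proof}
Let $\hat p=p/|p|$, so that $|\hat p-\lambda|\leq2\delta$ and $\hat p=\lambda+\Pi(p-\lambda)+O(\delta^2)$.

The assertion on caps is invariant under isometries, so to prove it we may suppose $0\in\inte K$. A cap containing $p$ then meets $\Sp$ in a closed disc of angular radius $\rho<\pi/2$. This disc contains $\hat p$, and its interior misses $\Lambda$. Fix $0<\epsilon<1$. If $\rho\geq\epsilon\delta$, the disc contains a disc of radius $\epsilon\delta$ that still contains $\hat p$. Its centre is within $3\delta$ of $\lambda$, and at angular distance at least $\epsilon\delta$ from $\Lambda$. This is impossible for small $\delta$. So $\rho=o(\delta)$, and the diameter of the cap is at most $2\rho$.

If $p\in\bar B\setminus\inte K$, then either $p\in\Lambda$, or a cap contains $p$ and $\pi(p)$. In both cases $p$, $\hat p$ and $\pi(p)$ are at mutual distances $o(\delta)$, which gives \eqref{eq:full}. If $|p|>1$, we apply this to $\hat p$, and use $\pi(p)=\pi(\hat p)$ and $p\cdot\lambda\geq\hat p\cdot\lambda$.
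\end{proof}

\begin{dfn}\label{dfn:conf}
An \emph{extended isometry} is a homeomorphism $f:\partial K\to\partial K'$ that restricts to an intrinsic isometry $S\to S'$. A point $\lambda\in\Lambda$ is a \emph{conformal point} of $f$ if $\lambda$ and $f(\lambda)$ are full, and
$$f(x)=f(\lambda)+L(x-\lambda)+o(|x-\lambda|),\qquad x\in\partial K~,$$
where $L$ is a linear map of $\R^n$ that vanishes at $\lambda$ and restricts to a similarity from $\lambda^\perp$ onto $f(\lambda)^\perp$.
\end{dfn}

If $g$ is an isometry of $\H^n$, then $g\circ f$ and $f$ have the same conformal points. By \eqref{eq:full} we have $x-\lambda=\Pi(x-\lambda)+o(|x-\lambda|)$ on $\partial K$, and similarly on $\partial K'$. So $f(\lambda)$ is a conformal point of $f^{-1}$, with the inverse similarity.

We orient $\partial K$ and $\partial K'$ as boundaries of bodies of $\R^n$. An extended isometry then has a degree $\pm1$.

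\begin{lem}\label{lem:sign}
If $\deg f=(-1)^m$ and $\lambda$ is a conformal point with $f(\lambda)=\lambda$, then $\det(I-L)\geq0$.
\end{lem}

\begin{proof}
By \eqref{eq:full}, $(1-t)\lambda$ is interior to $K$ and to $K'$ for small $t>0$. So near $\lambda$ both bodies lie under graphs over $\lambda^\perp$, and $\Pi$ gives charts of $\partial K$ and $\partial K'$ with the same orientation. In these charts the differential of $f$ at the origin is $L|_{\lambda^\perp}=\sigma Q$, with $\sigma>0$ and $Q$ orthogonal. Hence $\det Q=(-1)^m$. So the multiplicity of the eigenvalue $-1$ of $Q$ has the parity of $m$, and the multiplicity of the eigenvalue $1$ is even. It follows that $\det(I-L)=\det(I-\sigma Q)$ is a product of factors of the form $(1-\sigma)^2$, $1+\sigma$ and $|1-\sigma e^{i\theta}|^2$.
\end{proof}

We will need the elementary case of the Sard theorem, for maps defined on arbitrary sets.

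\begin{lem}\label{lem:sard}
Let $A\subset\R^m$ and $h:A\to\R^m$. Suppose that at every point of $A$ the map $h$ has a differential relative to $A$ which is singular. Then $h(A)$ has measure zero.
\end{lem}

\begin{proof}
We may suppose that $A$ is bounded and that the differentials have norm at most $k$. Fix $0<\epsilon<1$. Let $A_j$ be the set of $x\in A$ at which the remainder of the first order expansion is at most $\epsilon|y-x|$ for $|y-x|\leq1/j$. If a cube has diameter $\delta\leq1/j$, its intersection with $A_j$ is mapped into the $\epsilon\delta$-neighbourhood of an $(m-1)$-dimensional disc of radius $k\delta$. So $h(A_j)$ has outer measure at most $c\epsilon$, with $c$ independent of $j$ and $\epsilon$. The sets $A_j$ increase to $A$, so the same bound holds for $h(A)$.
\end{proof}

\subsection{Quasi-isometries}\label{sec:qi}

We use the following standard facts, see \cite[III.H]{BH} and \cite{DK}. Let $F$ be a quasi-isometry between two closed convex subsets of $\H^n$. It extends to a homeomorphism $\phi$ between their ideal boundaries, and $F(x)\to\phi(\lambda)$ when $x\to\lambda$. The image of a geodesic line or ray stays at uniformly bounded distance from the geodesic with the corresponding endpoints (Morse lemma).

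If $F$ is a quasi-isometry of the whole of $\H^n$, then $\phi$ is quasiconformal. As $m\geq2$, it has an invertible differential almost everywhere, and it belongs to $W^{1,q}$ for some $q>m$ \cite{Geh}.

\begin{lem}\label{lem:null}
The graph of a quasiconformal map $\phi$ of $\Sp$ over a set of measure zero has zero $m$-dimensional Hausdorff measure.
\end{lem}

\begin{proof}
In charts, the Morrey inequality gives for every cube $Q$
$$(\operatorname{diam}\phi(Q))^m\leq c\,|Q|^{1-m/q}\Big(\int_Q|D\phi|^q\Big)^{m/q}\leq c\int_Q(1+|D\phi|^q)~.$$
It remains to cover the set by non-overlapping cubes of small total volume.
\end{proof}

\section{A rigidity criterion}\label{sec:proof}

This section is devoted to the following statement.

\begin{thm}\label{thm:general}
Let $f:\partial K\to\partial K'$ be an extended isometry. Suppose that the graph of $f$ over the set of non-conformal points of $\Lambda$ has zero $m$-dimensional Hausdorff measure. Then $f|_S$ is a congruence.
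\end{thm}

The hypothesis is unchanged if $(C',f)$ is replaced by $(g(C'),g\circ f)$ for an isometry $g$. We say that $g$ is \emph{admissible} if $g\circ f$ has degree $(-1)^m$. The admissible isometries form one of the two components of the isometry group of $\H^n$.

\subsection{Coincidences}

Let $E$ be the space obtained by gluing the two exteriors $\H^n\setminus\inte C$ and $\H^n\setminus\inte C'$ along $f$. We identify their common boundary with $S$. Define continuous maps $P,P':E\to\H^n$ by
$$(P(z),P'(z))=\begin{cases}(z,\;f(\pi(z)))&\text{on }\H^n\setminus\inte C,\\(f^{-1}(\pi'(z)),\;z)&\text{on }\H^n\setminus\inte C'.\end{cases}$$
A \emph{coincidence} of an isometry $g$ is a point $z\in E$ with $P(z)=g(P'(z))$. It is \emph{exterior} if $z\notin S$.

The exterior coincidences of the identity are the fixed points of $f\circ\pi$ in $\H^n\setminus C$ and the fixed points of $f^{-1}\circ\pi'$ in $\H^n\setminus C'$. Those of $g$ correspond to those of the identity for the pair $(g(C'),g\circ f)$.

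\begin{lem}\label{lem:stable}
A fixed point of $f\circ\pi$ in $\H^n\setminus C$, or of $f^{-1}\circ\pi'$ in $\H^n\setminus C'$, is isolated and has index $1$. If $z$ is an exterior coincidence of $g$ and $V$ is a neighbourhood of $z$, then every isometry close enough to $g$ has a coincidence in $V$.
\end{lem}

\begin{proof}
Let $p\notin C$ be fixed by $f\circ\pi$, and let $U$ be a small closed hyperbolic ball centred at $p$, at distance $s>0$ from $C$. A segment of $U$ projects to a curve of $S$, whose length is preserved by $f$. By Lemma~\ref{lem:BF}, $f\circ\pi$ is $(1/\cosh s)$-Lipschitz on $U$. So it maps the convex set $U$ into its interior, $p$ is its only fixed point there, and the index is $1$. The same holds for $f^{-1}\circ\pi'$.

For the last assertion we may suppose that $g$ is the identity. If $g'$ is close to the identity, then $g'\circ f\circ\pi$ still maps $U$ into itself, so it has a fixed point in $U$. This is a coincidence of $g'$. On the other side, $g'^{-1}\circ f^{-1}\circ\pi'$ is treated in the same way.
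\end{proof}

\subsection{General position}

We say that $f$ is in \emph{general position} if each of its fixed points is a conformal point of $\Lambda$ with $\det(I-L)\neq0$.

\begin{lem}\label{lem:generic}
There are isometries $g$ arbitrarily close to the identity such that $g\circ f$ is in general position.
\end{lem}

\begin{proof}
Choose a half-space model $\R^m\times(0,\infty)$ with $\infty\notin\Lambda$. The isometries
$$g_{a,b}(y,t)=(ay+b,at),\qquad a>0,\ b\in\R^m~,$$
form a group of dimension $m+1$ that acts simply transitively on $\H^n$.

For $x\in S$ there is exactly one $(a,b)$ with $g_{a,b}(f(x))=x$. The hypersurface $S$ is locally a Lipschitz graph and $f$ preserves lengths, so $f|_S$ is locally Lipschitz. Hence $x\mapsto(a,b)$ is locally Lipschitz, and its image has measure zero in $\R^{m+1}$. By the Fubini theorem we can fix $a$ arbitrarily close to $1$ such that, for almost every $b$, the map $g_{a,b}\circ f$ has no fixed point on $S$.

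A point $\lambda\in\Lambda$ is fixed by $g_{a,b}\circ f$ if and only if $f(\lambda)\neq\infty$ and $h(\lambda)=b$, where $h(\lambda)=\lambda-af(\lambda)$. The image by $h$ of the non-conformal points is a locally Lipschitz image of a part of the graph over these points, so it has measure zero in $\R^m$. At a conformal point, $h$ has the differential $I-aDf(\lambda)$ relative to $\Lambda$. By Lemma~\ref{lem:sard}, the points where it is singular also have an image of measure zero. For $b$ outside these three null sets, $g_{a,b}\circ f$ is in general position.
\end{proof}

\subsection{Counting the coincidences}\label{sec:count}

\begin{prp}\label{prp:two}
An admissible isometry has at most two exterior coincidences.
\end{prp}

\begin{proof}
By Lemma~\ref{lem:stable}, three exterior coincidences would survive a small change of the isometry. So by Lemma~\ref{lem:generic} we may suppose that the isometry is the identity, that $\deg f=(-1)^m$, and that $f$ is in general position. Consider the maps with values in $\R^n$
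\begin{align*}
W(p)&=p-f(\pi(p)), &&p\in\R^n\setminus\inte K~,\\
W'(p)&=p-f^{-1}(\pi'(p)), &&p\in\R^n\setminus\inte K'~.
\end{align*}
They are continuous and differ from the identity by bounded maps.

We first compute their total degree. Let $v\notin W(\partial K)$. Denote by $w$ the degree of $(W-v)/|W-v|:\partial K\to\Sp$. On a large sphere the same expression has degree $1$, so the Brouwer degree of $W$ on $\R^n\setminus K$ at the value $v$ is $1-w$. On $\partial K$ we have
$$W'\circ f+v=-(W-v)~.$$
Hence $-v\notin W'(\partial K')$, and the degree $w'$ of $(W'+v)/|W'+v|$ on $\partial K'$ satisfies $w'\deg f=(-1)^nw$. That is, $w'=-w$. Therefore
\begin{equation}\label{eq:two}
\deg(W,\R^n\setminus K,v)+\deg(W',\R^n\setminus K',-v)=2~.
\end{equation}

Next we locate the zeros of $W$. A zero $p\notin K$ lies in $\partial K'\subset\bar B$. It cannot lie on $\Sp$, because then $\pi(p)\in S$ by Lemma~\ref{lem:ext}, and $f(\pi(p))\in B$. So the zeros of $W$ outside $K$ and those of $W'$ outside $K'$ are exactly the exterior coincidences. They are isolated, with local degree $1$.

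The remaining zeros of $W$, and of $W'$, are the fixed points $\lambda$ of $f$. At such a point, Definition~\ref{dfn:conf} and \eqref{eq:full} give
\begin{equation}\label{eq:lin}
W(p)=(I-L)(p-\lambda)+o(|p-\lambda|)~,
\end{equation}
and $\det(I-L)>0$ by Lemma~\ref{lem:sign} and general position. So $\lambda$ is an isolated zero. The same holds for $W'$, with the inverse similarity. In particular, $W$ and $W'$ have finitely many zeros.

Choose a unit vector $e$ that is orthogonal to no fixed point of $f$, and take $v=\epsilon e$ with $\epsilon>0$ small. As $W$ is proper, the solutions of $W=v$ are close to the zeros of $W$. Let $\lambda$ be a fixed point of $f$, and set $u=(I-L)^{-1}e$. The image of $L$ is $\lambda^\perp$, so $u\cdot\lambda=e\cdot\lambda$. By \eqref{eq:lin}, the solutions near $\lambda$ are of the form $p=\lambda+\epsilon u+o(\epsilon)$. There are two cases.
\begin{itemize}
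\item If $e\cdot\lambda<0$, the inequality in \eqref{eq:full} shows that there is no such solution.
\item If $e\cdot\lambda>0$, they all lie in the ball of centre $\lambda+\epsilon u$ and radius $\epsilon(e\cdot\lambda)/2$. This ball is disjoint from $\bar B$. On it we have $W(p)-v=(I-L)(p-\lambda-\epsilon u)+o(\epsilon)$, so the degree of $W$ on this ball at the value $v$ is $1$.
\end{itemize}
In particular $v\notin W(\partial K)$, and \eqref{eq:two} applies. The equation $W'=-v$ is treated in the same way. So the fixed points of $f$ give a non-negative contribution to the left hand side of \eqref{eq:two}, while each exterior coincidence contributes $1$.
\end{proof}

\subsection{Three normal lines}\label{sec:three}

For $x\in S$, choose a support hyperplane of $C$ at $x$ and one of $C'$ at $f(x)$, with outward unit normals $\nu$ and $\nu'$ for the hyperbolic metric. The two normal rays form a curve $z_x:\R\to E$ with
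$$P(z_x(s))=\exp_x(s^+\nu),\qquad P'(z_x(s))=\exp_{f(x)}(s^-\nu')~,$$
where $s^\pm=\max(\pm s,0)$. It meets $S$ only at $z_x(0)=x$. Curves of distinct points are disjoint, as $\pi(P(z_x(s)))=x$. For $x\neq y$, set
$$D_{xy}(s,t)=d\big(P(z_x(s)),P(z_y(t))\big)-d\big(P'(z_x(s)),P'(z_y(t))\big)~.$$

\begin{lem}\label{lem:exist}
Let $x_1,x_2,x_3$ be distinct points of $S$. There exist $s_1,s_2,s_3\in\R$ and an admissible isometry $g$ such that the three points $z_{x_i}(s_i)$ are coincidences of $g$.
\end{lem}

\begin{proof}
The first distance in $D_{xy}(s,t)$ is at most $s^++t^++d(x,y)$. By \eqref{eq:BF}, it is at least $s^++t^++2\log\sinh(d(x,y)/2)$. In the same way, the second one differs from $s^-+t^-$ by a bounded amount. So $D_{xy}(s,t)-(s+t)$ is bounded on $\R^2$. The continuous map
$$(s_1,s_2,s_3)\mapsto\big(D_{x_1x_2}(s_1,s_2),\,D_{x_1x_3}(s_1,s_3),\,D_{x_2x_3}(s_2,s_3)\big)$$
is thus the sum of an invertible linear map and a bounded map. By the Brouwer theorem it has a zero.

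For these values of the $s_i$, the triples $P(z_{x_i}(s_i))$ and $P'(z_{x_i}(s_i))$ have the same mutual distances, so an isometry $g$ sends the second to the first. Since $n\geq3$, three points lie in a hyperplane. Composing $g$ with the reflection in such a hyperplane if necessary, we make it admissible.
\end{proof}

\begin{lem}\label{lem:zero}
In Lemma~\ref{lem:exist}, necessarily $s_1=s_2=s_3=0$.
\end{lem}

\begin{proof}
By Proposition~\ref{prp:two}, at least one of the $s_i$ vanishes.

Suppose that $s_1,s_2\neq0$ and $s_3=0$. For small $\epsilon>0$ there is an isometry $g_\epsilon$ having $z_{x_3}(\epsilon)$ as a coincidence, with $g_\epsilon\to g$ as $\epsilon\to0$. By Lemma~\ref{lem:stable}, it also has exterior coincidences near $z_{x_1}(s_1)$ and $z_{x_2}(s_2)$. This contradicts Proposition~\ref{prp:two}.

Suppose that $s_1\neq0$ and $s_2=s_3=0$. Then $d(x_2,x_3)=d(f(x_2),f(x_3))$, and \eqref{eq:BF} gives, for $\epsilon>0$,
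$$D_{x_2x_3}(\epsilon,0)>0>D_{x_2x_3}(0,-\epsilon)~.$$
So $D_{x_2x_3}$ vanishes at a point $(s,t)$ of the open segment from $(\epsilon,0)$ to $(0,-\epsilon)$. Both $s$ and $t$ are non-zero, and there is an isometry $g_\epsilon$ having $z_{x_2}(s)$ and $z_{x_3}(t)$ as coincidences. We can choose it so that $g_\epsilon\to g$ as $\epsilon\to0$. Indeed, the only requirement on $g_\epsilon$ is to send one given unit tangent vector to another, and these vectors converge to two vectors matched by $g$. By Lemma~\ref{lem:stable}, $g_\epsilon$ has a third exterior coincidence near $z_{x_1}(s_1)$. This again contradicts Proposition~\ref{prp:two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $x_1\neq x_2$ be points of $S$, and choose any third point. By Lemmas~\ref{lem:exist} and~\ref{lem:zero}, $d(x_1,x_2)=d(f(x_1),f(x_2))$. A distance preserving map defined on a subset of $\H^n$ extends to an isometry, so $f|_S$ is the restriction of an isometry $g$.

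The interiors of $g(C)$ and $C'$ are components of $\H^n\setminus S'$. If they are equal, we are done. Otherwise they are separated by a hyperplane, which must contain their common boundary $S'$. Then $g(C)$ and $C'$ are the two half-spaces bounded by this hyperplane, and we compose $g$ with the reflection in it.
\end{proof}

\section{Proofs of the main results}\label{sec:appl}

Theorem~\ref{thm:graph} is a particular case of Theorem~\ref{thm:general}. In the other statements, $f$ is the restriction of a quasi-isometry from $C$ onto $C'$, with extension $\phi$ at infinity. By Section~\ref{sec:qi}, $f$ and $\phi|_\Lambda$ form a continuous bijection $\partial K\to\partial K'$. This is an extended isometry, which we still denote by $f$.

\subsection{Proof of Theorem~\ref{thm:main}}

Almost every $\lambda\in\Lambda$ is a density point at which $\phi$ is differentiable, with a similarity as differential. By Lemma~\ref{lem:null} and Theorem~\ref{thm:general}, it suffices to prove the following.

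\begin{lem}
Every such $\lambda$ is a conformal point of $f$.
\end{lem}

\begin{proof}
Let $L=D\phi(\lambda)\circ\Pi$. The point $\lambda$ is full. So for $z\in\Sp$ close to $\lambda$ there is $\mu\in\Lambda$ with $|z-\mu|=o(|z-\lambda|)$. Differentiability gives $|\phi(z)-\phi(\mu)|=o(|\phi(z)-\phi(\lambda)|)$. As $\phi$ is a homeomorphism of $\Sp$, the point $\phi(\lambda)$ is full.

The expansion of Definition~\ref{dfn:conf} holds on $\Lambda$. Let $x\in S$ and $\delta=|x-\lambda|\to0$. Take a geodesic through $x$ contained in a support hyperplane. By Lemma~\ref{lem:full}, its endpoints $\xi,\eta$ are within $o(\delta)$ of $x$. So $\phi(\xi)$ and $\phi(\eta)$ are both equal to $\phi(\lambda)+L(x-\lambda)+o(\delta)$. By the Morse lemma, $f(x)$ lies in the $R$-neighbourhood of the geodesic joining them, with $R$ independent of $x$. This neighbourhood has Euclidean diameter at most $c(R)|\phi(\xi)-\phi(\eta)|=o(\delta)$. Hence $f(x)=\phi(\lambda)+L(x-\lambda)+o(\delta)$.
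\end{proof}

\subsection{Proof of Theorem~\ref{thm:thin}}

\begin{lem}\label{lem:series}
Let $C$ be a convex domain, $o\in\H^n$, and let $(x_i)$ be points of $S$ at mutual distances at least $1$. Then $\sum_ie^{-m\,d(o,x_i)}<\infty$.
\end{lem}

\begin{proof}
The sets $V_i=\{p\in\Sp\setminus\Lambda:d(\pi(p),x_i)<1/2\}$ are open and disjoint. We claim that the visual measure of $V_i$ seen from $x_i$ is at least a constant $c(n)>0$.

To see this, move $x_i$ to the origin. Then $K\subset\{x:x\cdot\xi\leq0\}$ for some $\xi\in\Sp$. Let $p\in\Sp$ with $|p-\xi|\leq1/10$, and let $x=\pi(p)$. With the notation of Lemma~\ref{lem:ext}, $h_p(x)\leq h_p(0)=1$. Hence
$$1-|x|/10\leq1-p\cdot x\leq\sqrt{1-|x|^2}\leq1-|x|^2/2~.$$
So $|x|\leq1/5$ and $p\in V_i$, which proves the claim.

Seen from $o$, the visual measure of $V_i$ is therefore at least $c(n)e^{-m\,d(o,x_i)}$, and the lemma follows.
\end{proof}

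In Theorem~\ref{thm:thin}, the domains $C$ and $C'$ lie at bounded distance from $S$ and $S'$. So $f$ extends to a quasi-isometry $C\to C'$. Let $(x_i)$ be a maximal family of points of $S$ at mutual distances at least $\kappa$, where $\kappa\geq1$ is so large that the points $f(x_i)$ are at mutual distances at least $1$. Fix $o\in S$ and set $o'=f(o)$.

By the Morse lemma there is $R>0$ with the following property. For every $\lambda\in\Lambda$ there are infinitely many $i$ such that the ray from $o$ to $\lambda$ passes within $R$ of $x_i$, and the ray from $o'$ to $\phi(\lambda)$ passes within $R$ of $f(x_i)$. Let $O_i\subset\Sp\times\Sp$ be the set of pairs of endpoints of rays from $o$ and $o'$ that pass within $R$ of $x_i$ and $f(x_i)$ respectively. Then
$$\operatorname{diam}O_i\leq c\,\big(e^{-d(o,x_i)}+e^{-d(o',f(x_i))}\big)~.$$
By Lemma~\ref{lem:series}, applied to $C$ and to $C'$, the series $\sum_i(\operatorname{diam}O_i)^m$ converges. Every point of the graph of $\phi$ lies in infinitely many $O_i$. So this graph has zero $m$-dimensional Hausdorff measure, and Theorem~\ref{thm:graph} applies. \qed

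\subsection{Manifolds with convex boundary}

Let $M=C/\Gamma$ and $M'=C'/\Gamma'$. In Theorem~\ref{thm:manifold} and Corollary~\ref{cor:compact}, the map $h$ has a lift $F$ which is equivariant for an isomorphism $\rho:\Gamma\to\Gamma'$. It is bijective on the fibres of the coverings, so it restricts to an intrinsic isometry $f:S\to S'$.

It is enough to show that $f$ is a congruence, given by an isometry $g$. Indeed, for $\gamma\in\Gamma$ the isometry $\rho(\gamma)^{-1}g\gamma g^{-1}$ then fixes $S'$ pointwise and preserves $C'$. Either $S'$ lies in no hyperplane or $C'$ is a half-space, and in both cases this isometry is the identity. So $g$ descends to an isometry $M\to M'$, equal to $h$ on $\partial M$.

\begin{proof}[Proof of Corollary~\ref{cor:compact}]
By compactness, $F:C\to C'$ is a quasi-isometry and both domains have finite inradius. So $f$ is a congruence by Theorem~\ref{thm:thin}. The geodesic homotopy from $F$ to $g$ is equivariant, stays in $C'$, and is constant on $S$.
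\end{proof}

In Theorem~\ref{thm:manifold}, $F$ is a bi-Lipschitz map of $\H^n$. The conclusion follows from Theorem~\ref{thm:main} and the next lemma. Its proof is the geometric limit argument of \cite[Chapter~2]{McM}, which we repeat in dimension $n$.

\begin{lem}
Under the hypotheses of Theorem~\ref{thm:manifold}, $\phi$ is conformal at almost every point of $\Lambda$.
\end{lem}

\begin{proof}
There is $R>0$ such that every point of $C$ is moved at most $R$ by some non-trivial element of $\Gamma$. Almost every $\lambda\in\Lambda$ is full, is fixed by no non-trivial element of $\Gamma$, and is a point where $\phi$ has an invertible differential $L$. Fix such a point, and choose half-space coordinates in which $\lambda=0$ and $\phi(\lambda)=0$. Let $\delta_t$ be the dilation of ratio $t$. As $t\to0$, the homeomorphisms $\delta_t^{-1}\phi\,\delta_t$ converge to $L$ uniformly on the sphere. Since $\lambda$ is full and $C$ is convex, each point of $\H^n$ lies in $\delta_t^{-1}(C)$ for small $t$.

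Let $\epsilon$ be a Margulis constant. Suppose that for all small $t$ the point $(0,t)$ is moved less than $\epsilon$ by a non-trivial element of $\Gamma$. By the Margulis lemma, all these elements belong to one elementary subgroup. Then either one of them fixes $\lambda$, or $\lambda$ is a limit point of this subgroup, hence again a fixed point. Both cases are excluded. So there is a sequence $t_k\to0$ such that the non-trivial elements of $\Gamma_k=\delta_{t_k}^{-1}\Gamma\delta_{t_k}$ move $(0,1)$ at least $\epsilon$.

A subsequence of $(\Gamma_k)$ converges geometrically to a discrete group $\Gamma_\infty$, and every point of $\H^n$ is moved at most $R$ by a non-trivial element of $\Gamma_\infty$. So $\Gamma_\infty$ has an empty domain of discontinuity, and it contains an element $\gamma$ that does not fix $\infty$.

As $\phi$ conjugates $\Gamma$ to $\Gamma'$, the map $L\gamma L^{-1}$ is a uniform limit of M\"obius maps, hence a M\"obius map. So all the differentials of $\gamma$ preserve the quadratic form $y\mapsto|Ly|^2$ up to a factor. But $\gamma$ is an inversion followed by a similarity. Its differentials are therefore multiples of the maps $Qr$, where $Q$ is a fixed orthogonal map and $r$ runs through all the linear reflections of $\R^m$. Hence the form is invariant under products of two reflections, that is, under $SO(m)$. Thus $L$ is a similarity.
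\end{proof}

\end{document}
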